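\documentclass[leqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title{On a problem of Rudin for small exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rudin's $\Lambda(p)$-set problem asks whether the class of $\Lambda(p)$ sets depends on $p$. Bourgain solved it for $p>2$. We give an asymptotically sharp answer at the other end of the scale: for every $\varepsilon>0$ and all sufficiently small $p>0$, there is a $\Lambda(p)$ set of integers that is not a $\Lambda((1+\varepsilon)p)$ set. The sets can be chosen so that their closed span in $L^s(\T)$ has trivial dual for every $0<s<1$.
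\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Given $E\subseteq\Z$, call a trigonometric polynomial an $E$-polynomial if all its frequencies lie in $E$. For $0<p<\infty$, one says that $E$ is a $\Lambda(p)$ set if there is a constant $C$ such that
$$ \|f\|_{L^p(\T)}\le C\,\|f\|_{L^{p/2}(\T)} $$
for all $E$-polynomials $f$. The property becomes stronger as $p$ grows, and we define the critical exponent of $E$ by
$$ \alpha(E):=\sup\{p>0: E \text{ is a } \Lambda(p) \text{ set}\}. $$
Finite unions of lacunary sequences have $\alpha(E)=\infty$. The sharp dependence of their $\Lambda(p)$ constants on the sequence is discussed by Bakas in \cite[Section 5.1]{Bakas}. Here we are concerned with the finite values that $\alpha(E)$ can take.

In 1960, in \cite{Rudin}, Rudin introduced these classes and asked whether they are distinct. He showed that every even integer $p\ge4$ is a critical exponent. In 1989, in \cite{Bourgain}, Bourgain constructed, for every $p>2$, a $\Lambda(p)$ set that is not $\Lambda(q)$ for any $q>p$. Other proofs are given in \cite{Talagrand} and \cite{BIK}.

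Below $2$ the situation is different. In 1974, Bachelis and Ebenstein \cite{BE} proved that a $\Lambda(p)$ set with $1\le p<2$ is always $\Lambda(q)$ for some $q>p$ depending on the set. Hare \cite{Hare} extended this to $0<p<1$. These theorems leave open whether the classes $\Lambda(p)$, $0<p\le2$, are distinct or all the same. See \cite{Blei} for an account of the problem. We know of no published example of a set with $0<\alpha(E)<2$.

Our main result separates the classes near $p=0$ by any prescribed ratio of exponents.

\begin{thm}\label{main}
There exist $k_0\in\N$, a constant $c\in[1,\infty)$ and sets $E^{(k)}\subseteq\Z$, $k\ge k_0$, such that the sequence $\alpha(E^{(k)})$ is non-increasing and
\begin{equation}\label{asymptotic}
\lim_{k\to\infty}k\,\alpha(E^{(k)})=c.
\end{equation}
Consequently, for every $\varepsilon>0$ there is a $p_\varepsilon>0$ such that, for each $0<p<p_\varepsilon$, some $\Lambda(p)$ set of integers is not a $\Lambda((1+\varepsilon)p)$ set.
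\end{thm}

In particular, for every $q>0$ there is a set that is $\Lambda(p)$ for some $p>0$ but is not $\Lambda(q)$. Theorem \ref{main} falls short of a complete solution of Rudin's problem, since it does not separate every pair of exponents $p<q\le2$.

If $E$ is a $\Lambda(1)$ set and $0<s<1$, then the closure $L^s_E(\T)$ of the $E$-polynomials in $L^s(\T)$ is the Banach space $L^1_E(\T)$, on which all Fourier coefficients are continuous. By contrast, $L^s(\T)$ itself has no non-zero continuous linear functional \cite{Day}. For the spaces $L^s_E(\T)$ in general, see \cite{Shapiro}. Our second result shows that the $\Lambda(p)$ property for small $p$ is compatible with the latter extreme.

\begin{thm}\label{dual}
The sets in Theorem \ref{main} can be chosen so that each $E=E^{(k)}$ has the following properties.
\begin{enumerate}
\item For every $0<s<1$, the only continuous linear functional on $L^s_E(\T)$ is zero.
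\item There is a non-zero series $\sum_{n\in E}a_ne^{int}$ such that a subsequence of its symmetric partial sums tends to $0$ almost everywhere.
\end{enumerate}
\end{thm}

The building blocks of our sets are intersections of the cube $\{0,\dots,k\}^d$ with cosets of a lattice in $\Z^d$ that has no short vectors. If $f$ has its spectrum in such a block, then $|f|^{p/2}$ has its spectrum in the lattice, and so it satisfies a Poincar\'e inequality. On the other hand, $f$ has degree at most $k$ in each variable, so $|f|^{p/2}$ varies slowly when $p\le1/k$. Together these facts give a $\Lambda(1/k)$ inequality that is uniform in $d$.

We do not compute the critical exponent of the blocks. Instead we use the fact that $f\mapsto f^m$ maps blocks of degree $k$ to blocks of degree $mk$, which forces the limit in \eqref{asymptotic} to exist. The blocks are then glued along a tree and transferred to $\Z$.

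Several ingredients are adapted from elsewhere. The lattice comes from the counting argument behind the Gilbert--Varshamov and Minkowski--Hlawka bounds. Deducing integrability from a spectral gap goes back to Gromov and Milman \cite{GM}. The passage to large powers is modelled on Tian's $\alpha$-invariant \cite{Tian} and its approximation by sections of powers of a line bundle. Lemma \ref{tail} is a version of the self-improvement in \cite{BE, Hare}.

Section \ref{background} fixes the notation. Theorems \ref{main} and \ref{dual} are proved in Sections \ref{proof1} and \ref{proof2}, respectively, and Section \ref{remarks} contains two remarks.

\section{Notation and Background}\label{background}

\subsection{Notation}
We write $\T=\mathbb R/2\pi\Z$. Every torus carries its Haar probability measure $\PP$, and $\E$ denotes integration. For $n\in\Z^d$ put $e_n(x):=e^{in\cdot x}$. For $A\subseteq\Z^d$, an $A$-polynomial is a finite linear combination of the $e_n$ with $n\in A$. The same terms are used for subsets of $\Z^{(\N)}$, the group of finitely supported integer sequences.

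\subsection{$\Lambda(p)$ constants}
For a non-empty set $A$ and $p>0$, put
$$ \kappa_p(A):=\sup_f\frac{\E|f|^p}{(\E|f|^{p/2})^2}, $$
where $f$ runs over the non-zero $A$-polynomials. Thus $A$ is $\Lambda(p)$ exactly when $\kappa_p(A)<\infty$. This quantity is invariant under translations of $A$ and increases with $A$.

It is also non-decreasing in $p$. Indeed, by H\"older's inequality the function $\theta\mapsto\log\|f\|_{1/\theta}$ is convex, and the logarithm of the quotient above is minus the slope of its chord over $[1/p,2/p]$.

Suppose that $\kappa_p(A)\le\kappa$ and that $f\ne0$ is an $A$-polynomial. By the Paley--Zygmund inequality, $|f|^{p/2}$ exceeds half of its mean with probability at least $1/(4\kappa)$. Hence
\begin{equation}\label{PZ}
\PP(|f|>1)<\frac1{4\kappa}\quad\Longrightarrow\quad \E|f|^{p/2}\le2\quad\Longrightarrow\quad \E|f|^p\le4\kappa .
\end{equation}

\subsection{A fractional energy}
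For $g\in L^2(\T)$ let
$$ D(g):=\sum_{n\in\Z}|n|^{1/2}|\widehat g(n)|^2 .$$
By Parseval's identity and a change of variables, there is an absolute constant $c_1>0$ such that
\begin{equation}\label{energy}
D(g)=c_1\int_0^\infty\|g(\cdot+h)-g\|_2^2\,\frac{dh}{h^{3/2}} .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{proof1}

\subsection{The finite blocks}

\begin{lemma}\label{lattice}
For every $d\in\N$ there exist a prime $M_d\le2\cdot14^d$ and a vector $v_d\in\Z^d$ such that every non-zero $n\in\Z^d$ with $n\cdot v_d\equiv0 \pmod{M_d}$ satisfies $\sum_{i=1}^d|n_i|^{1/2}\ge d$.
\end{lemma}

\begin{proof}
Choose a prime $M_d\in(14^d,2\cdot14^d]$. Let $S$ be the set of non-zero $n\in\Z^d$ with $\sum_i|n_i|^{1/2}<d$. Since $\sum_{l\ge1}e^{-\sqrt l}\le\int_0^\infty e^{-\sqrt t}\,dt=2$, we have
$$ \#S\le e^d\Big(\sum_{l\in\Z}e^{-|l|^{1/2}}\Big)^d\le(5e)^d<M_d .$$
Each $n\in S$ has $|n_i|<d^2<M_d$ for all $i$, and so it is non-zero modulo $M_d$. A uniformly random $v\in\{1,\dots,M_d\}^d$ therefore satisfies $n\cdot v\equiv0$ with probability $1/M_d$. Hence some $v$ satisfies none of these $\#S$ congruences.
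\end{proof}

Fix $M_d$ and $v_d$ once and for all. For $k,d\in\N$ and $a\in\Z$ define
$$ A(k,d,a):=\big\{n\in\{0,\dots,k\}^d:\ n\cdot v_d\equiv a \pmod{M_d}\big\}. $$
Empty blocks will be ignored. Put
\begin{equation}\label{alphak}
\alpha_k:=\sup\Big\{p>0:\ \sup_{d,a}\kappa_p\big(A(k,d,a)\big)<\infty\Big\}.
\end{equation}

The lower bound for $\alpha_k$ rests on the following inequality of Bernstein type.

\begin{lemma}\label{bernstein}
Let $P$ be an algebraic polynomial of degree at most $k$, and let $\phi(t):=|P(e^{it})|^{1/(2k)}$. Then $D(\phi)\le\frac34\,\E\phi^2$.
\end{lemma}

\begin{proof}
We may assume that $P\ne0$. For $\zeta\in\mathbb C$, the function $t\mapsto\log|e^{it}-\zeta|$ lies in $L^2(\T)$ and has mean $\log\max(1,|\zeta|)$. It exceeds its mean by at most $\log2$. By the power series of the logarithm, its $n$-th Fourier coefficient has modulus at most $1/(2|n|)$ for $n\ne0$.

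Summing over the roots of $P$, we see that $u:=\log\phi$ satisfies
$$ u\le\E u+\tfrac12\log2,\qquad |\widehat u(n)|\le\frac1{4|n|}\quad(n\ne0). $$
The first bound and Jensen's inequality give $\|\phi\|_\infty^2\le2e^{2\E u}\le2\,\E\phi^2$. The second gives $D(u)\le\frac18\sum_{n\ge1}n^{-3/2}\le\frac38$.

Away from the finitely many zeros of $\phi$, the mean value theorem yields
$$|\phi(t)-\phi(t')|\le\|\phi\|_\infty|u(t)-u(t')|.$$
It now follows from \eqref{energy} that $D(\phi)\le\|\phi\|_\infty^2D(u)\le\frac34\,\E\phi^2$.
\end{proof}

\begin{prop}\label{lower}
For all $k,d,a$ one has $\kappa_{1/k}(A(k,d,a))\le4$. In particular, $\alpha_k\ge1/k$.
\end{prop}

\begin{proof}
Let $f$ be an $A(k,d,a)$-polynomial and put $\phi:=|f|^{1/(2k)}$. Translation by $2\pi v_d/M_d$ multiplies $f$ by $e^{2\pi ia/M_d}$, so it leaves $\phi$ unchanged. Thus $\widehat\phi(n)=0$ unless $n\cdot v_d\equiv0\pmod{M_d}$, and Lemma \ref{lattice} gives
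$$ d\sum_{n\ne0}|\widehat\phi(n)|^2\le\sum_{i=1}^d\ \sum_{n\in\Z^d}|n_i|^{1/2}|\widehat\phi(n)|^2 .$$
By Parseval's identity, the $i$-th inner sum is the energy $D$ of $\phi$ in the variable $x_i$, integrated over the other variables. When those are fixed, $f$ is a polynomial of degree at most $k$ in $e^{ix_i}$. So each inner sum is at most $\frac34\E\phi^2$ by Lemma \ref{bernstein}. Therefore $\E\phi^2-(\E\phi)^2\le\frac34\E\phi^2$, which is the claim.
\end{proof}

In the opposite direction, the lattice has small enough index for the blocks to carry highly concentrated polynomials.

\begin{lemma}\label{fejer}
There exist $l_0\in\N$ and, for each $d$, a polynomial $g_d\ge0$ on $\T^d$ with spectrum in
$$ B_d:=\big\{n\in\{-l_0,\dots,l_0\}^d:\ n\cdot v_d\equiv0\pmod{M_d}\big\}, $$
such that $\E g_d=1$ and $\E g_d^s\to0$ as $d\to\infty$ for every $0<s<1$.
\end{lemma}

\begin{proof}
The Fej\'er kernel $F_l$ of degree $l$ is non-negative and has mean $1$. As $l\to\infty$ it tends to $0$ uniformly away from the origin. By the Cauchy--Schwarz inequality, $\E F_l^{1/2}\to0$. Fix $l_0$ with $\E F_{l_0}^{1/2}\le1/8$. Put $R(x):=\prod_{i=1}^dF_{l_0}(x_i)$ and
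$$ g_d(x):=\frac1{M_d}\sum_{h=1}^{M_d}R\Big(x+\frac{2\pi hv_d}{M_d}\Big). $$
Then $g_d$ is a non-negative $B_d$-polynomial of mean $1$. Since the square root is subadditive,
$$ \E g_d^{1/2}\le M_d^{1/2}\,8^{-d}\le\sqrt2\cdot2^{-d}. $$
The other exponents follow from H\"older's inequality and $\E g_d=1$.
\end{proof}

Set $k_0:=2l_0$. Each $B_d$ is a translate of some $A(k_0,d,a)$, and $\kappa_1(B_d)\to\infty$ by Lemma \ref{fejer}. Hence $\alpha_{k_0}\le1$.

\begin{prop}\label{fekete}
The sequence $(\alpha_k)_{k\ge k_0}$ is non-increasing and takes values in $(0,1]$. Moreover, $k\alpha_k$ converges to a number $c\in[1,k_0]$.
\end{prop}

\begin{proof}
The blocks increase with $k$, so $\alpha_k$ is non-increasing. Thus $1/k\le\alpha_k\le1$ for $k\ge k_0$.

If $f$ is an $A(k,d,a)$-polynomial and $m\in\N$, then $f^m$ is an $A(mk,d,ma)$-polynomial. Since $|f^m|^{p/m}=|f|^p$, we obtain
$$ \kappa_p\big(A(k,d,a)\big)\le\kappa_{p/m}\big(A(mk,d,ma)\big), $$
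and therefore $\alpha_{mk}\le\alpha_k/m$.

Now fix $k\ge k_0$. For $K\ge k$ and $m=\lfloor K/k\rfloor$ we have
$$ K\alpha_K\le(m+1)k\,\alpha_{mk}\le\frac{m+1}{m}\,k\alpha_k .$$
So $\limsup_{K\to\infty}K\alpha_K\le k\alpha_k$ for every $k\ge k_0$. It follows that $K\alpha_K$ converges to $c:=\inf_{k\ge k_0}k\alpha_k$, and $1\le c\le k_0$.
\end{proof}

\subsection{Gluing the blocks}
For $p<2$, a uniform comparison of moments for independent random variables does not in general pass to their sums. Translation invariance supplies the additional estimate that is needed.

\begin{lemma}\label{tail}
Let $0<p\le1$, and let $A\subseteq\Z^d$ satisfy $\kappa_p(A)\le\kappa$. Let $X$ be an $A$-polynomial with $\sigma:=\E\min(1,|X|^2)\le1/(100\kappa)$. Then
$$ \tau:=\E\big[|X|^p\chi_{\{|X|>1\}}\big]\le3200\,\kappa^2\sigma .$$
\end{lemma}

\begin{proof}
We may assume that $\tau>0$, so that $\sigma>0$. Put $\delta:=1/(100\kappa)$ and $N:=\lfloor\delta/\sigma\rfloor$, and note that $N\ge\delta/(2\sigma)$. Let $\omega=(r_i,y_i)_{i\le N}$ consist of independent uniform signs $r_i$ and independent uniform points $y_i\in\T^d$. Define
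$$ Y_i(x):=r_iX(x+y_i),\qquad F_\omega:=\sum_{i=1}^NY_i .$$
Each $F_\omega$ is an $A$-polynomial. As functions of $(x,\omega)$, the $Y_i$ are independent and symmetric, and $|Y_i|$ has the law of $|X|$.

For $I\subseteq\{1,\dots,N\}$, let $G_I$ be the event that $|Y_i|\le1$ for all $i\in I$ and $|\sum_{i\in I}Y_i|\le1/2$. A union bound, together with Chebyshev's inequality for $\sum_{i\in I}Y_i\chi_{\{|Y_i|\le1\}}$, shows that $G_I$ fails with probability at most $N\sigma+4N\sigma\le5\delta$.

Take first $I=\{1,\dots,N\}$. By Markov's inequality, for a set of $\omega$ of probability at least $4/5$ we have $\PP_x(|F_\omega|>1)<1/(4\kappa)$. For these $\omega$, \eqref{PZ} gives $\E_x|F_\omega|^p\le4\kappa$.

Next, write $G_i$ for $G_I$ when $I$ is the complement of $\{i\}$, and put
$$ Z(\omega):=\sum_{i=1}^N\E_x\big[|Y_i|^p\chi_{\{|Y_i|>1\}}(1-\chi_{G_i})\big]. $$
Since $G_i$ is independent of $Y_i$, we have $\E_\omega Z\le5\delta N\tau$. So $Z\le N\tau/2$ with probability at least $9/10$.

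Choose an $\omega$ with both properties. The sets $\{|Y_i|>1\}\cap G_i$ are disjoint, and $|F_\omega|\ge|Y_i|/2$ on the $i$-th of them. Hence
$$ 4\kappa\ge\E_x|F_\omega|^p\ge2^{-p}(N\tau-Z)\ge N\tau/4 .$$
Thus $\tau\le16\kappa/N\le3200\,\kappa^2\sigma$.
\end{proof}

Let $A_j\subseteq\Z^{d_j}$, $j\in\N$, be finite sets containing $0$. We regard them as subsets of different summands of $\bigoplus_j\Z^{d_j}$. A \emph{tree with blocks $A_j$} is a set $E=\bigcup_jE_j$, where
\begin{equation}\label{tree}
E_0=\{0\},\qquad E_j=E_{j-1}\cup(u_j+A_j)\quad\text{for some }u_j\in E_{j-1}.
\end{equation}

\begin{prop}\label{glue}
Let $0<p\le1$, and suppose that $\kappa_p(A_j)\le\kappa$ for all $j$. Then every tree $E$ with blocks $A_j$ satisfies $\kappa_p(E)\le C(\kappa)$, where $C(\kappa)$ depends only on $\kappa$.
\end{prop}

\begin{proof}
We use truncation and centring, as in the three-series theorem. For $w\in\mathbb C=\mathbb R^2$ put
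$$ \Psi(w):=1-e^{-|w|^2},\qquad T(w):=we^{-|w|^2}. $$
Then $\nabla\Psi=2T$, and
\begin{equation}\label{elementary}
\tfrac12\min(1,|w|^2)\le\Psi(w)\le\min(1,|w|^2),\quad |T(w)|^2\le\Psi(w),\quad w-T(w)=w\Psi(w).
\end{equation}
Write $\rho(g):=\E\min(1,|g|)$. This functional is subadditive, and it satisfies $\E\Psi(g)\le\rho(g)\le(2\E\Psi(g))^{1/2}$.

\smallskip
\emph{Step 1: decomposition.} Let $f=f_N$ be an $E_N$-polynomial, where $N\ge1$. We define $E_j$-polynomials $f_j$ by downward induction.

Given $f_j$, write $f_j=f'+e_{u_j}g$, where $f'$ is an $E_{j-1}$-polynomial and $g$ is an $A_j$-polynomial. The continuous function $b\mapsto\E\Psi(g-b)$ is less than $1$ and tends to $1$ at infinity. So it attains its minimum at some $b_j\in\mathbb C$. Put $X_j:=g-b_j$ and $f_{j-1}:=f'+b_je_{u_j}$. Then
$$ f_j=f_{j-1}+e_{u_j}X_j .$$
Here $X_j$ is an $A_j$-polynomial, because $0\in A_j$. It depends only on the $j$-th group of variables, while $f_{j-1}$ and $e_{u_j}$ depend only on the earlier groups. By the minimality of $b_j$,
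\begin{equation}\label{centred}
\E T(X_j)=0,\qquad \sigma_j:=\E\Psi(X_j)\le\E\Psi(f_j).
\end{equation}
For the second statement, fix the earlier variables and use that $\Psi$ is radial.

For $0\le l\le N$ put $\Sigma_l:=\sum_{j>l}\sigma_j$, and write $f-f_l=U_l+V_l+W_l$, where
\begin{gather*}
U_l:=\sum_{j>l}e_{u_j}T(X_j),\qquad V_l:=\sum_{j>l}e_{u_j}X_j\Psi(X_j)\chi_{\{|X_j|\le1\}},\\
W_l:=\sum_{j>l}e_{u_j}X_j\Psi(X_j)\chi_{\{|X_j|>1\}}.
\end{gather*}
By \eqref{centred}, the terms of $U_l$ are martingale differences. So \eqref{elementary} gives
\begin{equation}\label{UVW}
\E|U_l|^2\le\Sigma_l,\qquad \E|V_l|\le\Sigma_l,\qquad \PP(W_l\ne0)\le2\Sigma_l .
\end{equation}
In particular, $\rho(f-f_l)\le4\Sigma_l^{1/2}$ whenever $\Sigma_l\le1$.

\smallskip
\emph{Step 2: one increment.} Consider
$$ \Delta(w,z):=\Psi(w+z)-\Psi(w)-\nabla\Psi(w)\cdot T(z). $$
All derivatives of $\Psi$ are bounded, $T$ is bounded, and $|z-T(z)|\le|z|^3$. Using Taylor's formula when $|z|\le1$, we see that $|\Delta|$ and $|\nabla_w\Delta|$ are at most a constant times $\min(1,|z|^2)$. Also $\Delta(0,z)=\Psi(z)$. Hence there is an absolute constant $C_0\ge1$ such that
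$$ \Delta(w,z)\ge\big(1-C_0\min(1,|w|)\big)\Psi(z). $$
Take $w=f_{j-1}$ and $z=e_{u_j}X_j$, and integrate first in the $j$-th group of variables. Since $T(z)=e_{u_j}T(X_j)$, the gradient term vanishes by \eqref{centred}. We obtain
\begin{equation}\label{increment}
\E\Psi(f_j)-\E\Psi(f_{j-1})\ge\big(1-C_0\rho(f_{j-1})\big)\sigma_j .
\end{equation}

\smallskip
\emph{Step 3: a small sum has small terms.} We claim that there is an absolute constant $\eta_0\in(0,1/2]$ with the following property. If $\E\Psi(f)\le\eta\le\eta_0$, then $\Sigma_0\le2\eta$ and $\rho(f_0)\le1/2$.

We prove that $\Sigma_l\le2\eta$ by downward induction on $l$, starting from $\Sigma_N=0$. Suppose that this holds for some $l\ge1$. For $j\ge l$ we then have
$$ \rho(f_j)\le\rho(f)+4\Sigma_j^{1/2}\le5(2\eta)^{1/2}. $$
By \eqref{centred}, $\sigma_l\le\rho(f_l)$. It follows that
$$ \rho(f_{l-1})\le\rho(f_l)+(2\sigma_l)^{1/2}\le 5(2\eta)^{1/2}+\sqrt{10}\,(2\eta)^{1/4}. $$
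If $\eta_0$ is small enough, then $\rho(f_j)\le1/(2C_0)$ for all $j\ge l-1$. Summing \eqref{increment} over $j\ge l$ gives $\frac12\Sigma_{l-1}\le\E\Psi(f)\le\eta$. This completes the induction, and its last step also gives $\rho(f_0)\le1/2$.

\smallskip
\emph{Step 4: conclusion.} Put $\eta:=\min(\eta_0,1/(400\kappa))$, and normalise $f\ne0$ so that $\E|f|^{p/2}=\eta$. Since $\Psi(w)\le|w|^{p/2}$, Step 3 applies. The constant $f_0$ therefore satisfies $|f_0|\le1/2$, and
$$ \sum_j\E\min(1,|X_j|^2)\le4\eta\le\frac1{100\kappa}. $$
Thus Lemma \ref{tail} applies to every $X_j$. As $t\mapsto t^p$ is subadditive, we get
$$\E|W_0|^p\le3200\,\kappa^2\cdot4\eta\le32\kappa.$$
By \eqref{UVW}, both $\E|U_0|^p$ and $\E|V_0|^p$ are at most $1$. Hence $\E|f|^p\le3+32\kappa$. We conclude that $\kappa_p(E)\le(3+32\kappa)\eta^{-2}$.
\end{proof}

\subsection{Transference to the integers}
The following substitution of a lacunary sequence is standard. We include the proof because we need it for all exponents at once.

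\begin{lemma}\label{transfer}
Let $b_i\in\N$ for $i\in\N$, and let $Q:=\{n\in\Z^{(\N)}:|n_i|\le b_i\text{ for all }i\}$. There are positive integers $\lambda_j>2\sum_{i<j}b_i\lambda_i$ with the following property. For each $s>0$ there is a constant $C_s$ such that every $Q$-polynomial $f$ satisfies
\begin{equation}\label{equivalent}
C_s^{-1}\,\E|f|^s\le\E_t|f(\lambda_1t,\lambda_2t,\dots)|^s\le C_s\,\E|f|^s .
\end{equation}
The map $\pi(n):=\sum_in_i\lambda_i$ is injective on $Q$.
\end{lemma}

\begin{proof}
Put $\lambda_1:=1$, and suppose that $\lambda_1,\dots,\lambda_{j-1}$ have been chosen. Let $\mathcal V_j$ be the space of trigonometric polynomials $g(t,y)$ of degree at most $\sum_{i<j}b_i\lambda_i$ in $t$ and at most $b_j$ in $y$.

For $G\in C(\T^2)$ we have $\E_tG(t,\lambda t)\to\E G$ as the integer $\lambda$ tends to infinity. The convergence is uniform on compact subsets of $C(\T^2)$. The set
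$$ \{|g|^s:\ g\in\mathcal V_j,\ \|g\|_\infty=1,\ 1/j\le s\le j\} $$
is compact, and the means of its elements are bounded away from $0$. So we may choose $\lambda_j>2\sum_{i<j}b_i\lambda_i$ such that the ratio
$$ \E_t|g(t,\lambda_jt)|^s\big/\,\E|g|^s $$
lies in $[1-2^{-j},1+2^{-j}]$ for all non-zero $g\in\mathcal V_j$ and all $s\in[1/j,j]$.

For any other $s>0$, this ratio lies between two positive constants depending on $j$ and $s$. This follows by compactness, because the substitution $y=\lambda_jt$ is injective on $\mathcal V_j$.

Now substitute $x_j=\lambda_jt$ in $f$ one variable at a time, keeping the later variables fixed and then integrating over them. For a given $s$, all but finitely many steps change the integral by a factor in $[1-2^{-j},1+2^{-j}]$. This proves \eqref{equivalent}. The injectivity of $\pi$ follows from the growth of $(\lambda_j)$.
\end{proof}

\subsection{Completion of the proof}\label{completion}
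Fix $k\ge k_0$. Let $\mathcal A_k$ be the countable family of all sets $A(k,d,a)-n$ with $n\in A(k,d,a)$. Each of them contains $0$.

Construct a tree $E$ as in \eqref{tree}, with blocks from $\mathcal A_k$, such that
\begin{equation}\label{everywhere}
\text{every pair in } E\times\mathcal A_k \text{ occurs as } (u_j,A_j) \text{ for infinitely many } j.
\end{equation}
To do so, number the points of $E$ in the order in which they appear. Run through a list that contains every element of $\N\times\mathcal A_k$ infinitely often. At the entry $(i,A)$, attach $A$ to the $i$-th point if that point already exists, and otherwise skip the entry.

If $p<\alpha_k$, then $p<1$, and $\kappa_p(E)<\infty$ by \eqref{alphak} and Proposition \ref{glue}. If $p>\alpha_k$, then $\kappa_p(E)=\infty$, because $E$ contains a translated copy of every block $A(k,d,a)$.

All coordinates of all points of $E$ lie in $[-k,k]$. Apply Lemma \ref{transfer} with $b_i=k$, and put $E^{(k)}:=\pi(E)$. By \eqref{equivalent}, $\alpha(E^{(k)})=\alpha_k$. Proposition \ref{fekete} now gives the first assertion of the theorem.

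For the second, let $\varepsilon>0$. By \eqref{asymptotic}, there is a $k_1\ge k_0$ such that $\alpha_k<(1+\varepsilon)\alpha_{k+1}$ for all $k\ge k_1$. Put $p_\varepsilon:=\alpha_{k_1}$. Given $p<p_\varepsilon$, let $k\ge k_1$ be the largest index with $\alpha_k>p$. Then
$$ p<\alpha(E^{(k)})<(1+\varepsilon)\alpha_{k+1}\le(1+\varepsilon)p .$$
So $E^{(k)}$ is a $\Lambda(p)$ set and is not a $\Lambda((1+\varepsilon)p)$ set. This proves Theorem \ref{main}.

\section{Proof of Theorem \ref{dual}}\label{proof2}

We keep the tree $E$ and the map $\pi$ of Subsection \ref{completion}. For each $d$, the set $B_d$ of Lemma \ref{fejer} is contained in a member of $\mathcal A_k$.

Let $u\in E$. By \eqref{everywhere}, we can place $g_d$ in an arbitrarily late group of variables in such a way that $e_ug_d$ is an $E$-polynomial. Its coefficient at $u$ is $1$. Each of its other frequencies has a non-zero coordinate in that late group. If the last non-zero coordinate of $n\in E$ has index $i$, then $|\pi(n)|>\lambda_i/2$.

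Lemma \ref{fejer} and \eqref{equivalent} therefore give the following statement.

\smallskip
$(*)$ \emph{Let $n\in E^{(k)}$, $0<s<1$, $\delta>0$ and $L\in\N$. There is an $E^{(k)}$-polynomial $h$ such that $\|h\|_s\le\delta$ and $h-e_n$ has no frequency in $[-L,L]$.}
\smallskip

\subsection{Proof of (1)}
Let $\varphi$ be a continuous linear functional on $L^s_{E^{(k)}}(\T)$. Then $|\varphi(f)|\le C\|f\|_s$ for some constant $C$. Fix $n\in E^{(k)}$, and take $h$ from $(*)$ with $L\ge|n|$, so that $\widehat h(n)=1$. If $J$ exceeds twice the degree of $h$, then
$$ e_n=\frac1J\sum_{j=1}^Je^{-2\pi ijn/J}\,h\Big(\cdot+\frac{2\pi j}J\Big). $$
Each translate of $h$ is an $E^{(k)}$-polynomial with the same $L^s$ quasi-norm. Hence $|\varphi(e_n)|\le C\delta$. Since $\delta$ is arbitrary, $\varphi$ vanishes on all $E^{(k)}$-polynomials, and so $\varphi=0$.

\subsection{Proof of (2)}
Put $S_0:=1$. This is an $E^{(k)}$-polynomial, since $0\in E^{(k)}$. Suppose that $S_{m-1}$ has been defined, and choose an integer $L_{m-1}\ge m$ that exceeds its degree. For each frequency $n$ of $S_{m-1}$, take $h_n$ from $(*)$ with $s=1/2$ and $L=L_{m-1}$. Define
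$$ S_m:=\sum_n\widehat{S_{m-1}}(n)\,h_n .$$
If $\delta$ is small enough, then $\E|S_m|^{1/2}\le2^{-m}$.

The difference $S_m-S_{m-1}$ has no frequency in $[-L_{m-1},L_{m-1}]$. So the $S_m$ are symmetric partial sums of a single series with spectrum in $E^{(k)}$ and constant term $1$. Since $\sum_m\E|S_m|^{1/2}<\infty$, we have $S_m\to0$ almost everywhere. This proves Theorem \ref{dual}.

\section{Remarks}\label{remarks}

\begin{rmk}
Since $\alpha_k\le1$, the theorems of Bachelis--Ebenstein \cite{BE} and Hare \cite{Hare} show that $E^{(k)}$ is not a $\Lambda(\alpha_k)$ set. Thus $E^{(k)}$ is a $\Lambda(p)$ set exactly when $p<\alpha_k$.
\end{rmk}

\begin{rmk}
The proof gives $\alpha_k\ge c/k$ for all $k\ge k_0$. It determines neither $c$ nor the rate of convergence in \eqref{asymptotic}, so the threshold $p_\varepsilon$ is not effective. It is natural to expect that every number in $(0,1]$ is a critical exponent. The map $f\mapsto f^m$ is available only for integers $m$, and our argument does not prove this.
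\end{rmk}

\end{document}
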